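# Explicit, efficiently decodable codes at the half-Singleton bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** A linear $[n,k]$ code corrects at most $n-2k+1$ insertions and deletions. Random Reed–Solomon and algebraic geometry codes approach this half-Singleton bound, but those results give neither explicit codes nor efficient decoders. We give both, in two settings.

For all $n$ and $k$, we construct in deterministic polynomial time a Reed–Solomon code that meets the bound exactly, and we decode it in polynomial time from $(1-\varepsilon)n-2k$ errors. Its symbols have polynomially many bits. Over alphabets of constant size, we construct explicit subfield-linear codes of the optimal rate $(1-\delta)/2-\varepsilon$, with a polynomial-time decoder for a $\delta$ fraction of errors.

## 1. Introduction

An *insdel error* is the insertion or deletion of one symbol. A code of length $n$ corrects $e$ insdel errors exactly when no two distinct codewords have a common subsequence of length $n-e$.

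The half-Singleton bound of Cheng, Guruswami, Haeupler and Li [CGHL] says that a linear $[n,k]$ code corrects at most $n-2k+1$ errors. Correcting a $\delta$ fraction therefore forces rate at most $(1-\delta)/2+o(1)$. Gross, Con and Yaakobi [GCY] proved the same rate bound for codes that are linear only over a subfield of the alphabet.

### Previous results

**Existence.** Random linear codes approach the bound [CGHL]. Reed–Solomon (RS) codes meet it exactly over fields of size $n^{O(k)}$ [CST2], and random RS codes approach it over fields of size $O_\varepsilon(n)$ [CGLZ]. Guan and Wei [GW], whose paper is our starting point, showed that random algebraic geometry codes approach it over fields of size $2^{O(1/\varepsilon^2)}$; see also [VHT].

**Explicit codes over constant alphabets.** The best efficiently decodable subfield-linear codes have rate $(1-\delta)/4-\varepsilon$ [CST1] or $1/2-\delta-\varepsilon$ [GCY]. For fully linear codes, [GCY] obtains $1/2-2\sqrt\delta-\varepsilon$. These rates fall short of the bound for every $\delta\in(0,1)$.

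**Explicit RS codes.** The deterministic construction in [CST2] uses a field of size $n^{k^{O(k)}}$. It runs in polynomial time only for $k=O(\log n/\log\log n)$. Small fields are known for $k=2$ [CST3] and, with a loss in the number of errors, for fixed $k$ [LTZ].

**Decoding RS codes.** One can decode $e$ errors in polynomial time when $ek=O(n)$ [BCWY], which at constant rate allows only a constant number of errors. The decoder of [FKZ] reaches the bound in time $O(n^{k+3})$. Explicit constructions and efficient decoding are both posed as open problems in [CGLZ].

### New results

**Theorem 1.** Fix a prime power $q$ and $\delta,\varepsilon\in(0,1)$. There is $s=\mathrm{poly}(q/\varepsilon)$ such that, for all large $n$, there is an $\mathbb F_q$-linear code $C\subseteq(\mathbb F_{q^s})^n$ of rate at least $(1-\delta)/2-\varepsilon$ that corrects $\delta n$ insdel errors. Construction, encoding and decoding take deterministic polynomial time.

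By the upper bound of [GCY], this rate is optimal for every $\delta$.

**Theorem 2.** Fix $\varepsilon>0$. Given $n$ and $k$ with $2k-1\le n$, one can construct in deterministic time $\mathrm{poly}(n)$ a finite field $K$ of characteristic $2$ and distinct $\alpha_1,\dots,\alpha_n\in K$ such that the RS code
$$\{(f(\alpha_1),\dots,f(\alpha_n)) : f\in K[x],\ \deg f<k\}$$
has the following properties.

* **(a)** It corrects $n-2k+1$ insdel errors, so it meets the half-Singleton bound exactly.
* **(b)** It can be decoded from $(1-\varepsilon)n-2k$ insdel errors in deterministic time $O_\varepsilon(n^{c})$, where $c$ is an absolute constant.

Running times count bit operations.

**Limitations.** The codes of Theorem 1 are linear over a subfield of constant index. Those of Theorem 2 are fully linear, but their field is large: our unoptimized bound is $\log|K|=O_\varepsilon(n^{18}\log n)$. We do not obtain full linearity and a small alphabet at the same time. Removing the $\varepsilon n$ in Theorem 2(b) also remains open.

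**Method.** Nonlinear codes locate their symbols by appending a fixed label to each position [HS]. A linear code cannot do this. We store the label in the *valuation* of the symbol, meaning its degree or order of vanishing in an auxiliary variable. A label becomes unreadable only where a leading coefficient vanishes, and this happens in at most about $k$ positions. Another $k$ positions determine the message, which accounts for the $2k$ in the bound.

Section 3 proves Theorem 1. Sections 4 and 5 prove Theorem 2 and do not depend on Section 3.

## 2. Preliminaries

Fix $\varepsilon=1/r$ with $r$ an integer. We prove the theorems with a constant multiple of $\varepsilon$ in place of $\varepsilon$.

An *alignment* is a set of pairs of integers that can be listed so that both coordinates strictly increase. Suppose $z$ arises from a word $c$ of length $n$ by at most $e\le n$ errors. Then $z$ has length $n'\le 2n$. The surviving symbols give an alignment of *correct pairs* $(i,j)$ with $c_i=z_j$. If there are $A$ correct pairs and $b=n'-A$, then
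$$A-b\ge n-e. \tag{1}$$

Whether a given word is within $e$ errors of $z$ can be tested by dynamic programming. So, for a code that corrects $e$ errors, it suffices to compute a polynomial-size list containing the transmitted codeword.

**Fact 3** (synchronization strings [HS, CHLSW]). There is $Q=\mathrm{poly}(r)$ such that one can construct, in deterministic polynomial time, *labels* $\lambda_1,\dots,\lambda_n\in[Q]$ with the following property. Every alignment in $[n]^2$ has at most $\varepsilon^3n$ pairs $(i,i')$ with $i\ne i'$ and $\lambda_i=\lambda_{i'}$.

We fix these labels. The next lemma is a variant of the repeated matching decoder of [HS].

**Lemma 4.** Let $n'\le2n$, and let $\Lambda_1,\dots,\Lambda_{n'}\subseteq[Q]$ have size at most $r$. Call $(i,j)$ *allowed* if $\lambda_i\in\Lambda_j$. In polynomial time one can compute $\mathcal P\subseteq[n]\times[n']$ such that:

* each $i$ occurs in at most $2r^2$ pairs, and each $j$ in at most $|\Lambda_j|$ pairs;
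* every alignment has at most $3\varepsilon n$ allowed pairs outside $\mathcal P$.

*Proof.* An allowed pair $(i,j)$ has the *token* $(j,\lambda_i)$. By dynamic programming, find a largest alignment of allowed pairs whose tokens are unused. If it has fewer than $\varepsilon n$ pairs, stop. Otherwise add it to $\mathcal P$, mark its tokens as used, and repeat. There are at most $2rn$ tokens, hence at most $2r^2$ rounds. This gives the first property.

Let $\mathcal A$ be any alignment. At the end, fewer than $\varepsilon n$ of its allowed pairs have unused tokens. Any other allowed pair $(i,j)\in\mathcal A\setminus\mathcal P$ had its token used by some $(i',j)$ with $i'\ne i$ and $\lambda_{i'}=\lambda_i$. Within one round, these pairs $(i,i')$ form an alignment, so there are at most $\varepsilon^3n$ of them. Over all rounds there are at most $2\varepsilon n$. ∎

## 3. Constant alphabets

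Put $\rho=(1-\delta)/2-3\varepsilon$. We will obtain rate at least $\rho-5\varepsilon$, so we may assume $\rho\ge5\varepsilon$. For a space $W$ of words, write $W_i=\{c\in W:c_i=0\}$.

### 3.1 A base code

We use one result on the Hamming metric.

**Fact 5** ([HRW, Theorem A.1]). There are absolute constants $c_1,c_2>0$ with the following property. Fix $\ell\ge2$ and an even power $q'\ge\ell^{c_1/\varepsilon}$ of a prime. For all large $n$, one can construct in deterministic polynomial time a linear code in $\mathbb F_{q'}^n$ of rate at least $1-\varepsilon$ and relative distance at least $c_2\varepsilon^2$. Given a list of $\ell$ symbols for each position, one can find in deterministic polynomial time all codewords that lie in the lists at all but $c_2\varepsilon^2n$ positions.

The following lemma applies the Alon–Edmonds–Luby construction [AEL] to this code. Property (a) is a subspace design property, as in [GGH]. We include the proof because we need both properties in one code.

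**Lemma 6.** For all large $n$, one can construct in polynomial time an $\mathbb F_q$-linear code $C_0\subseteq\Sigma^n$ of rate at least $\rho-4\varepsilon$, where $\dim_{\mathbb F_q}\Sigma=\mathrm{poly}(qr)$, such that:

* **(a)** $\sum_i\dim W_i\le\rho n\dim W$ for every subspace $W\subseteq C_0$ of dimension at most $2$.
* **(b)** Given a list of $2r^2$ symbols for each position, one can find in polynomial time all codewords that lie in the lists in at least $\rho n$ positions.

*Proof.* Take an explicit $d$-regular bipartite expander with $n$ vertices on each side and normalized second singular value $\mu$, where $\mu^2\le c_2\varepsilon^4/(q+3)$. A power of a constant-degree expander gives $d=\mathrm{poly}(qr)$.

Let $\varphi$ be a function from the right vertices to $[0,2]$. Call a left vertex *good for* $\varphi$ if the average of $\varphi$ over its edges exceeds $\mathbb E\varphi-\varepsilon$. By Chebyshev's inequality, all but $c_2\varepsilon^2n/(q+3)$ left vertices are good.

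Let $u\ge5r$ be an integer, and let $\kappa$ be the largest even integer at most $(\rho-2\varepsilon)ud$. We need a linear *inner encoding* $\mathbb F_q^\kappa\to(\mathbb F_q^u)^d$ such that
$$\sum_{e=1}^d\dim V_e\le(\rho-\varepsilon)d\dim V\qquad\text{whenever }V\subseteq\mathbb F_q^\kappa,\ \dim V\le2. \tag{2}$$
Here $V_e$ consists of the messages in $V$ whose $e$-th symbol is zero.

For dimension $a\in\{1,2\}$ there are at most $q^{a\kappa}$ choices of $V$ and at most $(q+3)^d\le q^{3d}$ choices of the subspaces $V_e$. A random linear map therefore violates (2) in dimension $a$ with probability at most $q^{a\kappa+3d-ua(\rho-\varepsilon)d}\le q^{-2d}$. So an inner encoding exists, and exhaustive search finds it in constant time. By (2), any set of more than $(\rho-\varepsilon)d$ symbols determines the message.

Put $\ell=(2r^2+1)^d$. Choose $u=\mathrm{poly}(r)$ large enough that $q^\kappa\ge\ell^{c_1/\varepsilon}$, and take the code of Fact 5 over $\mathbb F_{q^\kappa}$. Write each of its codewords on the left vertices. Encode each symbol onto the $d$ incident edges, and let each right vertex collect its $d$ edge symbols. This defines $C_0$, with $\Sigma=\mathbb F_q^{ud}$ and rate at least $(1-\varepsilon)\kappa/(ud)\ge\rho-4\varepsilon$.

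(a) We use induction on $\dim W$, the case $W=0$ being trivial. For each of the at most $q+2$ proper subspaces $U\subset W$, put $\varphi_U(i)=\dim((W_i+U)/U)$. The space $W$ is nonzero on at least $c_2\varepsilon^2n$ left vertices. One of these, $v$, is therefore good for every $\varphi_U$.

Let $U$ be the subspace of $W$ vanishing at $v$. Applying (2) to the image $W/U$ at $v$ gives $\mathbb E\varphi_U\le\rho\dim(W/U)$. Since $\dim W_i=\varphi_U(i)+\dim U_i$, induction finishes the proof.

(b) At each left vertex, list the messages whose encoding is consistent with the input lists on more than $(\rho-\varepsilon)d$ edges. There are at most $\ell$ of them. Suppose a codeword lies in the input lists on a set $S$ of at least $\rho n$ positions. Its message is then listed at every left vertex that is good for the indicator of $S$. Now apply Fact 5. ∎

### 3.2 The code

Put $w_i=2Q\lambda_i^2+\lambda_i$, so that $w_i\le M:=3Q^3$. These weights have the following property.

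> **(3)** For every integer $\Delta$, every alignment has at most $\varepsilon^3n+1$ pairs $(i,i')$ with $i\ne i'$ and $w_i-w_{i'}=\Delta$.

For $\Delta=0$ this is Fact 3. If $\Delta\ne0$, its residue modulo $2Q$ determines $\lambda_i-\lambda_{i'}$, and then $\Delta$ determines both labels. Each label occurs at most $\varepsilon^3n+1$ times, as we see by aligning each occurrence with the next. This proves (3).

Let $D=rM$. A message is a polynomial $x\in C_0[t]$ of degree less than $D$, that is, a sequence of $D$ codewords of $C_0$. Its $i$-th coordinate is a polynomial $x_i\in\Sigma[t]$. Define
$$\operatorname{Enc}(x)=(t^{w_1}x_1,\dots,t^{w_n}x_n).$$
Separating two colliding words by unequal shifts is reminiscent of ZigZag decoding [GK].

The encoding is $\mathbb F_q$-linear and injective. Its alphabet is $\Sigma^{D+M}$, which has dimension $s=\mathrm{poly}(qr)$. Its rate is at least $(\rho-4\varepsilon)D/(D+M)\ge\rho-5\varepsilon$.

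**Lemma 7.** For large $n$, a common subsequence of two distinct codewords has length at most $2\rho n+5\varepsilon n<(1-\delta)n$.

*Proof.* Let $x\ne y$, and take an alignment whose pairs $(i,i')$ satisfy $t^{w_i}x_i=t^{w_{i'}}y_{i'}$. Let $W$ be the $\mathbb F_q$-span of $x$ and $y$, and let $\mathcal D$ be the set of degrees of its nonzero elements. For $d\in\mathcal D$, let $W^d\subseteq C_0$ consist of the $t^d$-coefficients of the elements of $W$ of degree at most $d$. Then
$$|\mathcal D|\le\sum_{d\in\mathcal D}\dim W^d=\dim W\le2.$$

View the pairs as directed edges on $[n]$. The components are loops and monotone paths, which are the *chains* of [CGLZ, GW]. Delete every $r$-th edge of each path. This removes at most $\varepsilon n$ edges and leaves components with at most $r$ vertices.

Next discard each component containing two distinct vertices with $w_i-w_{i'}\in\mathcal D-\mathcal D$. For each $a<r$, the pairs joined by a directed path of length $a$ form an alignment. By (3), we discard at most $3r(\varepsilon^3n+1)$ components. For large $n$ they contain at most $4\varepsilon n$ edges.

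Let $S$ be a remaining component, with $m$ edges. Consider the space
$$N=\Big\{(u^{(i)})_{i\in S}\in W^S:\ \sum_{i\in S}t^{w_i}u^{(i)}_i=0\Big\}.$$
An edge $(i,i')$ with $i\ne i'$ gives the element of $N$ with $x$ in place $i$ and $-y$ in place $i'$. Along a path these elements are linearly independent. A loop gives the nonzero element $x-y$. Hence $\dim N\ge m$.

Define the *height* of a tuple to be $\max_i(w_i+\deg u^{(i)})$. The possible heights $w_i+d$, for $(i,d)\in S\times\mathcal D$, are all distinct. Take a tuple in $N$ of height at most $w_i+d$. Only its $i$-th term can contribute to the coefficient of $t^{w_i+d}$ in the sum defining $N$. Thus the $t^d$-coefficient of $u^{(i)}$ lies in $(W^d)_i$. If that coefficient is zero, the tuple has smaller height. Filtering $N$ by height therefore gives
$$m\le\dim N\le\sum_{i\in S}\sum_{d\in\mathcal D}\dim (W^d)_i.$$
Summing over the components and using Lemma 6(a), we find that at most $2\rho n$ edges remain. ∎

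### 3.3 Decoding

Let $z$ arise from $\operatorname{Enc}(x)$ by at most $\delta n$ errors. By (1), there are at least $2\rho n+6\varepsilon n$ correct pairs. We test $x=0$ directly. Otherwise we try all $D$ possible values of $d=\deg x$, and put
$$\Lambda_j=\{a\in[Q]:2Qa^2+a=\deg z_j-d\}.$$
Each of these sets has at most one element.

By Lemma 6(a), the leading coefficient of $x$ vanishes in at most $\rho n$ positions. For the right $d$, every correct pair at any other position is allowed. Lemma 4 thus gives a set $\mathcal P$ containing at least $\rho n$ correct pairs.

For each $a<D$, give position $i$ the list of the $t^{w_i+a}$-coefficients of those $z_j$ with $(i,j)\in\mathcal P$. Lemma 6(b) returns a polynomial-size list containing the $t^a$-coefficient of $x$. Since $D$ is constant, the product of these $D$ lists has polynomial size. It contains $x$, and by Lemma 7 no other message encodes to a word within $\delta n$ errors of $z$. This proves Theorem 1. ∎

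## 4. Evaluation points that meet the bound exactly

We first work over a function field. Let $p$ be a prime with $2n^5<p\le4n^5$, and let $\mathbb F$ be a field containing distinct elements $\gamma_0,\dots,\gamma_{p-1}$. Let $e(\theta,i)\in\{0,\dots,p-1\}$ be the residue of $\theta^i$ modulo $p$. With variables $s$ and $t$, define
$$\beta_i=t^i\prod_{\theta=0}^{p-1}(s-\gamma_\theta)^{e(\theta,i)}\qquad(i\in[n]).$$

The exponents $e(\theta,i)$ are the hashing weights of Klivans and Spielman [KS]. Isolating weights were recently used to construct higher-order MDS Reed–Solomon codes in quasipolynomial time [CGGGRZ]. Here the factor $t^i$ will leave only polynomially many obstructions, so one round of hashing suffices.

**Proposition 8.** Let $(I_j,J_j)_{j=1}^{2k-1}$ be an alignment in $[n]^2$ with $I_j=J_j$ for at most $k-1$ values of $j$. Suppose that $f,g\in\mathbb F(s,t)[x]$ have degree less than $k$ and satisfy $f(\beta_{I_j})=g(\beta_{J_j})$ for all $j$. Then $f$ and $g$ are equal and constant.

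### Valuations

Let $\Gamma=\mathbb Q\oplus\mathbb Q\xi$, ordered so that $\xi$ is a positive infinitesimal. The *standard part* of $a+b\xi$ is $a$.

Suppose that a nonzero $y\in\mathbb F(s)(t)$ has degree $d$ in $t$ and leading coefficient $c(s)$. For $\theta\in\{0,\dots,p-1\}$, put
$$\deg_\theta y=d-\xi\operatorname{ord}_{s=\gamma_\theta}c,\qquad\deg_\theta0=-\infty.$$
This function is additive on products and satisfies $\deg_\theta(y+y')\le\max(\deg_\theta y,\deg_\theta y')$. The values
$$\tau_i=\deg_\theta\beta_i=i-e(\theta,i)\xi$$
increase with $i$.

To a nonzero polynomial $f=\sum_{a<k}f_ax^a$, associate the function
$$F(u)=\max_a(\deg_\theta f_a+au)\qquad(u\in\Gamma).$$
It is convex and piecewise linear, with slopes in $\{0,\dots,k-1\}$. We say that such a function *breaks* where its slope increases, and we call the increase its *jump*. If $F$ does not break at $\tau_i$, a single term attains the maximum there. Hence:

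> **(4)** $\deg_\theta f(\beta_i)\le F(\tau_i)$, and strict inequality implies that $F$ breaks at $\tau_i$.

A bar denotes the function on $\mathbb Q$ obtained by taking standard parts. The jump of $\bar F$ at $u$ is the total jump of $F$ over the points with standard part $u$. Note that $\bar F(u)=\max_a(\deg_tf_a+au)$ **does not depend on $\theta$**.

### Proof of Proposition 8

First suppose that $f=g$ is nonconstant. Subtract $f(0)$, so that $F$ is strictly increasing. By (4), each pair with $I_j\ne J_j$ forces a break of $F$ at $\tau_{\max(I_j,J_j)}$. This gives at least $k$ distinct breaks, which is impossible.

It remains to rule out $f\ne g$. Subtract a common constant so that $f(\beta_{I_1})=g(\beta_{J_1})=0$. Neither polynomial is now zero, since otherwise the other would have $2k-1$ roots and also be zero.

Fix $\theta$, and let $F,G,H$ be the functions associated with $f,g,f-g$. At every point, the maximum of $F,G,H$ is attained at least twice. By (4), $F$ has slope at least $1$ after $\tau_{I_1}$, and $G$ has slope at least $1$ after $\tau_{J_1}$.

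Steps 1–4 produce an integer relation among the $\tau_i$. Steps 5–6 show that such a relation cannot hold for every $\theta$.

**Step 1: two convex strands.** Put $U=\max(F,G,H)$ and $L=\min(F,G,H)$. We construct convex functions $\phi_1,\phi_2$, called *strands*, with $\{\phi_1(u),\phi_2(u)\}=\{U(u),L(u)\}$ for all $u$.

Cut $\Gamma$ at finitely many points so that $F,G,H,U,L$ are linear on each piece. Join the pieces of $U$ and $L$ as follows.

* At a cut where $U>L$, join $U$ to $U$ and $L$ to $L$. Near this point, one of $F,G,H$ equals $L$ and the other two equal $U$. Both joins are therefore convex.
* At a cut where $U=L$, the two slopes on either side are the smallest and largest slopes of $F,G,H$ on that side. Join smallest to smallest and largest to largest. Both joins are convex because $F,G,H$ are.

In either case, if all of $F,G,H$ break at the cut, then both strands do. The total jump of the two strands is at most $2k-2$.

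**Step 2: demands and bridges.** A *demand at $i$* records that a specified one of $F,G,H$ breaks at $\tau_i$. Using (4), we make the following records.

* The first pair makes two demands: on $F$ at $I_1$, and on $G$ at $J_1$.
* A pair with $j\ge2$ and $I_j=J_j$ makes a demand on $H$ at $I_j$.
* For $j\ge2$ and $I_j\ne J_j$, compare $F(\tau_{I_j})$ with $G(\tau_{J_j})$. If the first is larger, the pair makes a demand on $F$ at $I_j$. If the second is larger, it makes a demand on $G$ at $J_j$. If they are equal, call the pair a *bridge*.

There are $2k$ demands and bridges in total. The *span* of a pair is the closed interval between its two indices.

> **(5)** Suppose that a pair with $j\ge2$ and $I_j\ne J_j$ is a bridge, or makes its demand at the smaller of its two indices. Then $\bar F\ne\bar G$ throughout its span.

To see this, assume by symmetry that $I_j>J_j$. The hypothesis gives $\bar F(I_j)\le\bar G(J_j)$. Both functions are nondecreasing. Moreover, $\bar F$ strictly increases just before $I_j$, and $\bar G$ strictly increases after $J_j$. Hence $\bar F<\bar G$ on $[J_j,I_j]$.

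Over such a span, the strands are $F$ and $G$ in a fixed order.

**Step 3: counting jumps.** Each index occurs at most once in $I$ and once in $J$, so it carries at most two demands. If $i$ carries two, there are two possibilities.

* We have $i=I_1=J_1$. Then $F,G,H$ all break at $\tau_i$.
* The demands are on $F$ and $G$ and come from different pairs. The later pair has $i$ as its smaller index, so $\bar F(i)\ne\bar G(i)$ by (5).

In both cases, both strands break at $\tau_i$.

Call $i$ a *crossing* if it carries a demand but neither strand breaks at $\tau_i$. A crossing carries only one demand. At a crossing, the strands have equal values and different slopes. Otherwise each of $F,G,H$ would agree with a single strand near $\tau_i$, and none of them would break.

We can now assign to every demand that is not at a crossing its own unit of jump of a strand, at the corresponding point $\tau_i$. Call bridges and crossings *events*, and let $E$ be their number. Exactly $2k-E$ units of jump are assigned, so at most $E-2$ are unassigned. In particular, $E\ge2$.

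Each event gives indices $(i_1,i_2)$ with $\phi_1(\tau_{i_1})=\phi_2(\tau_{i_2})$. For a crossing at $i$, these are $(i,i)$. For a bridge, they are $I_j$ for the strand equal to $F$ and $J_j$ for the strand equal to $G$.

These $E$ index pairs are distinct and form an alignment. Indeed, by (5) no crossing lies in the span of a bridge. If the spans of two bridges meet, the strands are $F$ and $G$ in the same order on both spans, and the monotonicity of $I$ and $J$ applies.

There are $E-1$ gaps between consecutive events and at most $E-2$ unassigned units. So there are consecutive events $(i_1,i_2)$ and $(i_1',i_2')$ such that:

> **(6)** For $c=1,2$, every unit of jump of $\phi_c$ in the open interval $(\tau_{i_c},\tau_{i'_c})$ is assigned to a demand.

**Step 4: an integer relation.** By (6), $\phi_c$ is linear on $[\tau_i,\tau_{i+1}]$ whenever $i_c\le i<i_c'$. Let $\mu_{c,i}$ be its slope there, and put $\mu_{c,i}=0$ for all other $i$. Set $\nu_i=\mu_{1,i}-\mu_{2,i}$. Subtracting the equations of the two events gives
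$$\sum_{i=1}^{n-1}\nu_i(\tau_{i+1}-\tau_i)=0,\qquad|\nu_i|<k. \tag{7}$$

The vector $\nu$ is nonzero. If the later event is a crossing at $i$, the slopes there differ, so $\nu_{i-1}\ne0$. If it is a bridge, say with $i_1'>i_2'$, then $\nu_{i_1'-1}=\mu_{1,i_1'-1}$. This is the slope of $F$ just before $\tau_{I_j}$ or of $G$ just before $\tau_{J_j}$, for some $j\ge2$. It is therefore at least $1$.

**Step 5: at most $2n^4$ vectors $\nu$ arise as $\theta$ varies.** The functions $\bar U$ and $\bar L$ do not depend on $\theta$. Hence $\nu$ is determined by the four event indices and by which of $\bar\phi_1,\bar\phi_2$ is larger at each point of the open interval
$$R=\big(\min(i_1,i_2),\ \max(i_1',i_2')\big).$$
The two functions differ near both ends of $R$. At a bridge this follows from (5), and at a crossing from the unequal slopes. We show that their order near the left end determines their order throughout $R$, by a rule independent of $\theta$.

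Let $[u,u']\subset R$ be a maximal interval on which $\bar U=\bar L$. By (5), we have $i_c<u\le u'<i_c'$ for $c=1,2$. So (6) applies to every break whose standard part lies in $[u,u']$.

By Step 3, an index $i\in[u,u']$ carries at most one demand. This demand does not depend on $\theta$. Indeed, the demands of the first pair and of pairs with $I_j=J_j$ never depend on $\theta$. By (5), any other pair involving $i$ makes its demand at its larger index, for every $\theta$.

It follows that the total jump of $\bar\phi_1$ and $\bar\phi_2$ at a point of $[u,u']$ is at most $1$. If it equals $1$, then the point is an index $i$ carrying a demand, and the strand breaks exactly at $\tau_i$.

*Case $u=u'$.* The difference of the two slopes is a nonzero integer on each side of $u$. It changes by at most $1$, so it keeps its sign. Thus the order of the strands reverses at $u$.

*Case $u<u'$.* The functions $\bar\phi_1$ and $\bar\phi_2$ coincide on $(u,u')$. They have no break there, since it would count twice. Let $a$ be their common slope. Then $\bar F,\bar G,\bar H$ also have slope $a$ there. Let $\Omega\subset\Gamma$ be the set of points with standard part in $(u,u')$.

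Just left of $u$, the lower of $\bar\phi_1,\bar\phi_2$ has slope $a$ and the upper has slope $a-1$. Among the points with standard part $u$, the lower strand has no break and the upper strand breaks only at $\tau_u$.

Let $X\in\{F,G,H\}$ name the function whose standard part is lowest just left of $u$. Let $Y$ name the function demanded at $u$. The function $X$ has no break with standard part $u$, so $Y$ is a different name. Thus $Y$ starts on the upper strand, and its single unit of jump occurs at $\tau_u$. Consequently, on $\Omega$, the formerly lower strand equals $X$ and the formerly upper strand equals $Y$.

The mirror argument at $u'$ gives distinct names $X'$ and $Y'$. On $\Omega$, the strand that is lower after $u'$ equals $X'$, and the strand that is upper after $u'$ equals $Y'$. All four names are independent of $\theta$.

Two 2-element subsets of $\{F,G,H\}$ must intersect. Let $Z$ be the alphabetically first name common to $\{X,Y\}$ and $\{X',Y'\}$. If the strands differ on $\Omega$, only one of them equals $Z$. This gives the rule: the order is preserved across $[u,u']$ if $Z=X=X'$ or $Z=Y=Y'$, and it is reversed otherwise.

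If the strands coincide on $\Omega$, we may exchange their numbers from $\Omega$ onward. This preserves Steps 1–4, with the two indices of each later event exchanged. We do so when necessary to make the same rule hold.

Thus $\nu$ is determined by four indices and one bit.

**Step 6: conclusion.** Take the coefficient of $\xi$ in (7) and reduce it modulo $p$. We get
$$(\theta-1)\sum_{i=1}^{n-1}\nu_i\theta^i\equiv0\pmod p.$$
Since $\nu\ne0$ and $|\nu_i|<p$, the left side is a nonzero polynomial in $\theta$ of degree at most $n$. Each $\nu$ can therefore arise for at most $n$ values of $\theta$. But every $\theta$ produces some $\nu$, so $p\le2n^5$. This contradicts the choice of $p$. ∎

## 5. Proof of Theorem 2

The case $k=1$ is the repetition code, so assume $k\ge2$.

### 5.1 The code and its distance

For an alignment $(I,J)$ as in Proposition 8, let $\Delta_{I,J}(x_1,\dots,x_n)$ be the determinant whose $j$-th row is
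$$(1,\ x_{I_j},\dots,x_{I_j}^{k-1},\ x_{J_j},\dots,x_{J_j}^{k-1}).$$
This is the verification determinant of [CST2, GW], and its degree is $k(k-1)<n^2$. Proposition 8 says that $\Delta_{I,J}(\beta)\ne0$.

An RS code on whose evaluation points all these determinants are nonzero corrects $n-2k+1$ errors. Indeed, suppose that distinct $f$ and $g$ give a common subsequence of length $2k-1$. At most $k-1$ of its pairs have $I_j=J_j$, since these give roots of $f-g$. The coefficients of $f$ and $g$ then give a nonzero kernel vector of the corresponding matrix.

Let $\mathbb F$ be the smallest field of characteristic $2$ with more than $p+Q!$ elements. Put $b_i(t)=\beta_i(t^{n^3},t)$, substituting $t^{n^3}$ for $s$. Since $\Delta_{I,J}(\beta)$ has degree less than $n^3$ in $t$, we have $\Delta_{I,J}(b)\ne0$. Its degree is less than
$$B:=n^2\max_i\deg b_i=O(n^{15}).$$

Choose distinct nonzero elements $a_1,\dots,a_n\in\mathbb F$. Also choose distinct nonzero elements $\zeta_\sigma\in\mathbb F$, one for each permutation $\sigma$ of $[Q]$. By the Chinese remainder theorem, compute $\alpha_i\in\mathbb F[t]$ of degree less than $h:=B+(Q+1)Q!$ such that
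$$\alpha_i\equiv b_i\pmod{t^B},\qquad
\alpha_i\equiv a_i(t-\zeta_\sigma)^{\sigma(\lambda_i)}\pmod{(t-\zeta_\sigma)^{Q+1}}\quad\text{for all }\sigma. \tag{8}$$
The $\alpha_i$ are distinct, and the first congruence gives $\Delta_{I,J}(\alpha)\ne0$.

Put $m=2n^3h+1$. An irreducible polynomial $\Pi\in\mathbb F[t]$ of degree $m$ can be found in deterministic polynomial time in characteristic $2$ [Sh]. Let $K=\mathbb F[t]/(\Pi)$. The differences $\alpha_i-\alpha_{i'}$ and the determinants $\Delta_{I,J}(\alpha)$ have degree less than $m$, so they remain nonzero in $K$. This proves part (a), with $\log|K|=O_\varepsilon(n^{18}\log n)$.

### 5.2 The decoder

Let $z\in K^{n'}$ arise from the codeword of $f$ by at most $n-2k-9\varepsilon n$ errors. With $A$ and $b$ as in (1),
$$A\ge2k+b+9\varepsilon n. \tag{9}$$
We put every constant $z_j$ on the list of candidates, so we may assume that $f$ is nonconstant.

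We use the weighted Guruswami–Sudan algorithm.

**Fact 9** ([GS]; see also [KV]). Suppose that distinct points of $K^2$ are given positive integer weights $\omega$. One can find all polynomials of degree less than $k$ whose graph has total weight greater than $\big((k-1)\sum\omega^2\big)^{1/2}$. In characteristic $2$ the algorithm is deterministic, and its time is polynomial in $k$, $\sum\omega$ and $\log|K|$.

**Step 1: lift to $\mathbb F(t)$.** Find a nonzero $y\in K$ such that every $yz_j$ has a representative $\tilde z_j\in\mathbb F[t]$ of degree less than $m-n^2h$. This imposes at most $2n^3h<m$ homogeneous $\mathbb F$-linear conditions on $y$, so Gaussian elimination finds one.

Take any $k+1$ correct pairs $(i,j)$, and form the determinant with rows $(1,\alpha_i,\dots,\alpha_i^{k-1},\tilde z_j)$. It is divisible by $\Pi$ and has degree less than $m$, so it is zero. Hence there is $\tilde f\in\mathbb F(t)[x]$ of degree less than $k$ with
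$$\tilde f(\alpha_i)=\tilde z_j\qquad\text{for every correct pair }(i,j).$$
It is nonconstant, because $f$ is nonconstant and $A\ge k$.

**Step 2: valuations restrict the labels.** Write $\tilde f=\sum_c\tilde f_cx^c$. Let $v_\sigma$ denote the order of vanishing at $t=\zeta_\sigma$. For $\ell\in[Q]$, put
$$V_\sigma(\ell)=\min_{1\le c<k}\big(v_\sigma(\tilde f_c)+c\ell\big),\qquad
B_{\sigma,\ell}=\{j:v_\sigma(\tilde z_j-\tilde f_0)\ge V_\sigma(\ell)\}.$$
The function $V_\sigma$ is strictly increasing. By (8), every correct pair $(i,j)$ satisfies
$$v_\sigma(\tilde z_j-\tilde f_0)\ge V_\sigma(\sigma(\lambda_i)). \tag{10}$$

We claim that, for each $\sigma$, equality holds in (10) for all but at most $k$ correct pairs. Let $c_\ell\le c_\ell'$ be the least and greatest exponents attaining the minimum in $V_\sigma(\ell)$. Consider positions with $\sigma(\lambda_i)=\ell$. The coefficient of $(t-\zeta_\sigma)^{V_\sigma(\ell)}$ in $\tilde f(\alpha_i)-\tilde f_0$ is a fixed nonzero polynomial evaluated at $a_i$. Its exponents lie in $[c_\ell,c_\ell']$, so it has at most $c_\ell'-c_\ell$ nonzero roots. Minimizing exponents cannot increase with $\ell$, so $c'_{\ell+1}\le c_\ell$. These root counts therefore sum to less than $k$, proving the claim.

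Define
$$\Lambda_j=\{a\in[Q]:j\in B_{\sigma,\sigma(a)}\text{ for every }\sigma\}.$$
For a correct pair, (10) gives $\lambda_i\in\Lambda_j$. If equality holds in (10) for $\sigma$, then $\lambda_i$ maximizes $\sigma$ on $\Lambda_j$. Exactly a $1/|\Lambda_j|$ fraction of all permutations have this maximizer. Averaging the claim over $\sigma$ gives
$$\sum_{(i,j)\text{ correct}}\frac1{|\Lambda_j|}\ge A-k. \tag{11}$$

**Step 3: constantly many guesses suffice.** The decoder does not know the sets $B_{\sigma,\ell}$. However, each is either empty or of the form $\{j:v_\sigma(\tilde z_j-\tilde z_{j_0})\ge c\}$ for some $j_0$ and $c$. For each $\sigma$, we can compute the family of all sets of these forms. Any two members are nested or disjoint.

Put $\eta=\varepsilon/(Q\cdot Q!)$. Greedily choose a maximal subfamily whose pairwise symmetric differences have size greater than $\eta n$. This subfamily has $O(\eta^{-2})$ members. To see this, group its members by size into intervals of length $\eta n/2$. The first group has at most one member. In any other group the members are pairwise disjoint, so there are at most $4/\eta$ of them.

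For every $(\sigma,\ell)$, guess a member of the corresponding subfamily. There are $O_\varepsilon(1)$ combined guesses, and we try them all. For one of them, every guessed set differs from $B_{\sigma,\ell}$ in at most $\eta n$ elements. The label sets $\Lambda'_j$ computed from that guess equal $\Lambda_j$ for all but $\varepsilon n$ indices $j$. We analyze this guess.

**Step 4: weighted interpolation.** Replace each $\Lambda_j'$ of size greater than $r$ by the empty set. Put $\omega_j=1/|\Lambda_j'|$, or $\omega_j=0$ if the set is empty. Apply Lemma 4 to the sets $\Lambda_j'$ to obtain $\mathcal P$.

Let $S$ be the sum of $\omega_j$ over the correct pairs in $\mathcal P$. Compared with (11), we lose at most $\varepsilon n$ from wrongly guessed sets, at most $\varepsilon n$ from sets larger than $r$, and at most $3\varepsilon n$ from Lemma 4. Writing $T=b+4\varepsilon n$ and using (9), we get
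$$S\ge A-k-5\varepsilon n\ge k+T.$$

At most $4\varepsilon n$ correct pairs with $\omega_j>0$ are missing from $\mathcal P$, and $b$ indices $j$ belong to no correct pair. Each $j$ occurs in at most $|\Lambda_j'|$ pairs of $\mathcal P$. Therefore
$$\sum_{(i,j)\in\mathcal P}\omega_j^2\le\sum_j\omega_j\le S+T.$$

For each $(i,j)\in\mathcal P$, give the point $(\alpha_i,z_j)\in K^2$ the weight $\omega_j$. If a point occurs more than once, keep its largest weight. Correct pairs give distinct points, so the graph of $f$ has weight at least $S$. Moreover,
$$S^2\ge S(k+T)>(k-1)(S+T).$$
Multiplying all weights by $r!$ makes them integers. Fact 9 then returns a list containing $f$. By part (a), $f$ is the only candidate whose codeword lies within the permitted number of errors of $z$.

Each guess takes time polynomial in $n$ with an absolute exponent, and there are $O_\varepsilon(1)$ guesses. This proves Theorem 2. ∎

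## References

* [AEL] N. Alon, J. Edmonds, M. Luby. Linear time erasure codes with nearly optimal recovery. FOCS 1995.
* [BCWY] A. Banerjee, R. Con, A. Wachter-Zeh, E. Yaakobi. Decoding insertions/deletions via list recovery. arXiv:2505.02452.
* [CGGGRZ] A. Chatterjee, S. Ghosh, Z. Guo, R. Gurjar, R. Raj, Z. Zhang. Deterministic constructions of Reed–Solomon codes beyond the Johnson bound. arXiv:2610.31922.
* [CGHL] K. Cheng, V. Guruswami, B. Haeupler, X. Li. Efficient linear and affine codes for correcting insertions/deletions. SIAM J. Discrete Math., 2023.
* [CGLZ] R. Con, Z. Guo, R. Li, Z. Zhang. Random Reed–Solomon codes achieve the half-Singleton bound for insertions and deletions over linear-sized alphabets. arXiv:2407.07299.
* [CHLSW] K. Cheng, B. Haeupler, X. Li, A. Shahrasbi, K. Wu. Synchronization strings: highly efficient deterministic constructions over small alphabets. SODA 2019.
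* [CST1] R. Con, A. Shpilka, I. Tamo. Explicit and efficient constructions of linear codes against adversarial insertions and deletions. IEEE Trans. Inf. Theory, 2022.
* [CST2] R. Con, A. Shpilka, I. Tamo. Reed–Solomon codes against adversarial insertions and deletions. IEEE Trans. Inf. Theory, 2023.
* [CST3] R. Con, A. Shpilka, I. Tamo. Optimal two-dimensional Reed–Solomon codes correcting insertions and deletions. arXiv:2311.02771.
* [FKZ] B. Fan, M. Kuijper, J. Zhu. Insdel decoding algorithms for maximum distance separable codes. arXiv:2610.34511.
* [GCY] R. Gross, R. Con, E. Yaakobi. Improved constructions of linear codes for insertions and deletions. arXiv:2509.26077.
* [GGH] R. Goyal, V. Guruswami, J.-T. Hsieh. Explicit constant-alphabet subspace design codes. arXiv:2604.15218.
* [GK] S. Gollakota, D. Katabi. ZigZag decoding: combating hidden terminals in wireless networks. SIGCOMM 2008.
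* [GS] V. Guruswami, M. Sudan. Improved decoding of Reed–Solomon and algebraic-geometry codes. IEEE Trans. Inf. Theory, 1999.
* [GW] Z. Guan, H. Wei. Random algebraic geometry codes approach the half-Singleton bound for insertions and deletions. arXiv, September 2026.
* [HRW] B. Hemenway, N. Ron-Zewi, M. Wootters. Local list recovery of high-rate tensor codes and applications. FOCS 2017; arXiv:1706.03383.
* [HS] B. Haeupler, A. Shahrasbi. Synchronization strings: codes for insertions and deletions approaching the Singleton bound. J. ACM, 2021.
* [KS] A. Klivans, D. Spielman. Randomness efficient identity testing of multivariate polynomials. STOC 2001.
* [KV] R. Koetter, A. Vardy. Algebraic soft-decision decoding of Reed–Solomon codes. IEEE Trans. Inf. Theory, 2003.
* [LTZ] H. Liu, C. Tang, Z. Zhou. The insertion-deletion distance of linear codes under random coordinate permutations. arXiv:2611.32240.
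* [Sh] V. Shoup. New algorithms for finding irreducible polynomials over finite fields. Math. Comp., 1990.
* [VHT] N. Verma, C. Hollanti, R. Tajeddine. Algebraic geometry codes approach the half-Singleton bound with constant field size. arXiv:2609.05017.
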